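# Exact Quantum Channel Simulation

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper determines how many bits, on average, a sender must transmit so that a receiver who shares entanglement with her reproduces a quantum channel with no error. For a single use, the cost is the Belavkin–Staszewski mutual information up to an additive $O(\log\log d)$ term, where $d$ is the product of the input and output dimensions. This quantity is not additive. We nevertheless give a single-letter characterization $\Gamma$ of the exact simulation rate, in terms of a complex interpolation norm, and show that $n$ uses cost $n\Gamma+O(\log n)$ bits. For a full-rank input, $\Gamma$ equals the rate for approximate simulation if and only if the joint input–output state commutes with the product of its marginals. The results hold for every channel if the receiver may talk back at no charge. They hold with one-way communication for all classical–quantum channels and all channels of full Kraus rank. The same argument gives a single-letter formula for the regularized Rains bound.

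## I. Introduction

What does it cost to simulate a source or a channel exactly rather than approximately? Kumar, Li, and El Gamal [1] raised this question for Wyner's common information [2] and for channel synthesis [3]. They asked whether the exact rate can exceed the approximate rate, and whether it has a single-letter characterization. For classical pairs with finite alphabets, both questions are now settled. Yu and Tan [4], [5] showed that the exact rate can be strictly larger, and Yu [6] proved that their single-letter achievability bounds are tight. The penalty disappears when common randomness is unlimited: a discrete memoryless channel can then be simulated exactly at expected rate $I(X;Y)$ [7], [8].

For quantum channels, to our knowledge, even this last case has been open. The quantum reverse Shannon theorem [9], [10] shows that, with unlimited entanglement, the rate for *approximate* simulation is the quantum mutual information $I(R;B)$. Exact simulation has been characterized for fixed-length codes assisted by no-signalling correlations [11], [12]. For variable-length codes, entropic quantities are known not to describe the one-shot cost even when a small error is allowed [13].

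In this paper we answer both questions of [1] for quantum channels with unlimited entanglement.

- The one-shot cost of exact simulation is given by the Belavkin–Staszewski (BS) relative entropy [14] (Theorem 1). This divergence previously arose in reverse tests [15] and in converse bounds on capacities [16].
- The exact simulation rate has a single-letter characterization (Theorem 2), although the one-shot quantity is not additive.
- The exact rate exceeds $I(R;B)$ unless the joint state commutes with the product of its marginals (Theorem 4).

Our converse allows free communication from the receiver to the sender. Our code uses this backward link with probability $O(1/n)$. We remove it for classical–quantum channels and for channels of full Kraus rank, which form an open dense set. We do not know whether it can always be removed.

The code is a heralded form of the convex split protocol [17]. It is related to probabilistic port-based teleportation [18] and to quantum rejection sampling [19], and it borrows from [1] the idea of repairing a small error by mixing. The single-letterization (Theorem 3) uses complex interpolation, which has been applied to entropy inequalities in [20], [21]. The work closest to that theorem is by Fang, Fawzi, and Fawzi [22], who approximate regularized relative entropies under a similar hypothesis, and by Beigi, Rubboli, and Tomamichel [23], who determine when regularization is unnecessary. We give a formula for the limit that holds also when regularization is necessary.

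Section II treats the one-shot problem. Section III establishes the single-letter characterization and compares it with the approximate rate. Section IV extends it to arbitrary inputs. Section V discusses computation and the application to entanglement theory.

## II. Definitions and Properties

All spaces are finite dimensional and logarithms are base 2. We write $H$ for the von Neumann entropy and $\|\cdot\|_2$ for the Hilbert–Schmidt norm, and we omit identity factors when no confusion can arise.

Let $\mathcal N$ be a channel from $A$ to $B$, of dimensions $d_A$ and $d_B$, and let $R$ be a copy of $A$. The Choi operator of a map $\mathcal M$ is $\sum_{i,j}|i\rangle\langle j|_R\otimes\mathcal M(|i\rangle\langle j|)$, and that of $\mathcal N$ is denoted by $J$. Averaging over the $d_A^2$ Weyl operators on $R$ shows that every $X\succeq0$ on a system $RF$ satisfies
$$X\preceq d_A\,I_R\otimes\operatorname{tr}_RX. \tag{1}$$

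Alice holds the channel input, and Bob must produce the output. A *simulation code* consists of

- an entangled state shared by Alice and Bob, independent of the input, and
- finitely many rounds of local operations and classical messages, after which Bob outputs a system $B$.

Bob's messages are free. Each of Alice's messages belongs to a prefix-free binary code, which may depend on her earlier messages. Let $m$ be the sequence of her messages and $\ell(m)$ its total length, so that $\sum_m2^{-\ell(m)}\le1$.

The code is *exact* if the overall map from $A$ to $B$ equals $\mathcal N$, and *one-way* if Bob sends nothing. For an input state $\rho$, let $L^*(\mathcal N,\rho)$ be the infimum of the expected length over exact codes. Let $L^*_\to(\mathcal N,\rho)\ge L^*(\mathcal N,\rho)$ be the infimum over exact one-way codes. The state $\rho$ enters only through the cost; exactness is required on all inputs.

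Write $J=KK^*$, where $K:E\to RB$ is injective and $r=\dim E$ is the Kraus rank. This determines $K$ up to a unitary on $E$. With $\rho_R=\rho^{\mathsf T}$, define the state $\omega=K^*\rho_RK$ on $E$ and the compact convex set
$$\mathcal C=\{u\succeq0:\ KuK^*\preceq I_R\otimes\sigma\text{ for some state }\sigma\text{ on }B\}. \tag{2}$$
Our one-shot quantity is
$$\hat I(\mathcal N,\rho)=\inf_{u\in\mathcal C,\ u\succ0}\ -\operatorname{tr}\omega\log u .$$
We call $\mathcal N$ *classical–quantum* if $\mathcal N(\rho)=\sum_x\langle x|\rho|x\rangle\rho_x$ for some states $\rho_x$.

**Theorem 1.** *Let $s=\lceil\log(2d_Ad_B)\rceil$. Then*
$$\hat I(\mathcal N,\rho)\le L^*(\mathcal N,\rho)\le\hat I(\mathcal N,\rho)+4\log s+17 .$$
*The upper bound also holds for $L^*_\to$ if $\mathcal N$ is classical–quantum and $\rho$ is diagonal. If $J\succeq\mu I$ with $\mu>0$, it holds for $L^*_\to$ with an additional term $O(1+s^{-1}\log(1/\mu))$.*

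We need the following concentration bound, which is of noncommutative Rosenthal type [24]. It is proved in Appendix A.

**Lemma 1.** *Let $\sigma\succ0$ be a state on $B$. Let $Z_1,\dots,Z_N$ be operators on $RB$ with $0\preceq Z_k\preceq\lambda^{-1}I_R\otimes\sigma$ and $\sum_k\operatorname{tr}_BZ_k=I_R$. On $F=B_1\cdots B_N$, put $\Sigma=\sigma^{\otimes N}$, and let $\tau_k$ be $Z_k$ on $RB_k$ tensored with $\sigma$ on every other $B_j$. Then*
$$\sum_k\tau_k=\Sigma^{1/2}(I+Y)\Sigma^{1/2},$$
*where $Y$ is Hermitian and $\operatorname{tr}(\Sigma Y^{2p})\le d_A(9p/\lambda)^p$ for every integer $1\le p\le\lambda$.*

*Proof of Theorem 1.*

*Converse:* Let $J_m$ be the Choi operator of the completely positive map that describes the runs in which Alice sends $m$. Exactness gives $\sum_mJ_m=KK^*$. Hence $J_m=KT_mK^*$ for a POVM $\{T_m\}$ on $E$, and $m$ has probability $\operatorname{tr}\omega T_m$.

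Now cut the forward link and give Bob the messages $m$, whatever Alice sends. Nothing reaches Bob from Alice, so the resulting channel has Choi operator $I_R\otimes\sigma_m$ for some state $\sigma_m$. This channel is a sum of completely positive maps, one for each sequence Alice may send. The term in which she sends $m$ has Choi operator $J_m$. Thus $J_m\preceq I_R\otimes\sigma_m$.

By Kraft's inequality, $u=\sum_m2^{-\ell(m)}T_m$ belongs to $\mathcal C$, and it is positive definite. The operator Jensen inequality gives
$$-\log u\preceq\sum_m\ell(m)T_m .$$
(For an infinite code, cap $\ell$ at a constant and let the cap grow.) Taking the trace against $\omega$ proves the lower bound.

*Achievability:* Fix $u\succ0$ in $\mathcal C$. Since $J\preceq d_AI$, the operator $I/(d_Ad_B)$ lies in $\mathcal C$, with $\sigma=I/d_B$. Therefore $v=\frac12\big(u+I/(d_Ad_B)\big)$ satisfies $v\succeq2^{-s}I$ and $KvK^*\preceq I_R\otimes\sigma$ for some state $\sigma\succ0$.

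Let $T_0$ be the spectral projector of $v$ for $[1,\infty)$, and let $T_j$ be the one for $[2^{-j},2^{-j+1})$, $1\le j\le s$. Then $KT_jK^*\preceq2^jI_R\otimes\sigma$. An eigenvalue $x$ at level $j$ satisfies $j\le1-\log x+x$. Since $\operatorname{tr}\omega v\le1$ and $-\log v\preceq I-\log u$, we obtain
$$\sum_jj\operatorname{tr}\omega T_j\le-\operatorname{tr}\omega\log u+3. \tag{3}$$

Set $\lambda=144s^3$. Introduce one copy of $B$, called a port, for each pair $k=(j,i)$ with $0\le j\le s$ and $1\le i\le2^j\lambda$. Put $Z_k=KT_jK^*/(2^j\lambda)$. Then $\sum_kZ_k=J$, and Lemma 1 applies.

Let $\epsilon=1/(2s)$. The scalar inequality $y\le\epsilon+\epsilon(y/\epsilon)^{2s}$ and the lemma with $p=s$ give
$$\sum_k\tau_k\preceq(1+\epsilon)I_R\otimes\Sigma+\Delta,\qquad \Delta\succeq0,\quad\operatorname{tr}\Delta\le\epsilon\, d_A4^{-s}.$$
By (1), $\Delta\preceq I_R\otimes d_A\operatorname{tr}_R\Delta$, and $d_A\operatorname{tr}\Delta\le\epsilon$. Hence there is a state $\beta\succ0$ on $F$ such that
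$$\tau_\perp:=I_R\otimes\beta-\frac{s}{s+1}\sum_k\tau_k\succeq0,\qquad\operatorname{tr}_F\tau_\perp=\frac{I_R}{s+1}.$$

The code operates as follows.

1. Alice and Bob share the canonical purification of $\beta$, with Bob holding $F$.
2. Alice measures her input together with her share. The POVM elements are the transposes of $\frac{s}{s+1}\beta^{-1/2}\tau_k\beta^{-1/2}$ and of $\beta^{-1/2}\tau_\perp\beta^{-1/2}$, and she uses their square roots as Kraus operators. The corresponding maps from $A$ to $F$ have Choi operators $\frac s{s+1}\tau_k$ and $\tau_\perp$.
3. On outcome $k=(j,i)$, she sends a flag bit, $j$, and $i$. Bob outputs port $k$. These outcomes contribute $\frac s{s+1}J$ in total.
4. On outcome $\perp$, she sends the opposite flag. This outcome has probability $1/(s+1)$ for every input, so it applies an isometry from $A$ to Alice's systems together with $F$. Bob teleports $F$ to Alice. She inverts the isometry, applies $\mathcal N$, and teleports the output using at most $2s$ bits. This contributes $\frac1{s+1}J$.

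The code is exact. By (3), its expected length is at most
$$1+\lceil\log(s+1)\rceil+\lceil\log\lambda\rceil+(-\operatorname{tr}\omega\log u+3)+\frac{2s}{s+1}\le-\operatorname{tr}\omega\log u+4\log s+17. \tag{4}$$
The code depends only on $u$, so (4) holds for all $\rho$ simultaneously. The one-way codes are given in Appendix B. ∎

### A. Properties of $\hat I$

Let $\hat I_n=\hat I(\mathcal N^{\otimes n},\rho^{\otimes n})$, and let $\mathcal C_n$ be the set (2) for $K^{\otimes n}$. The set $\mathcal C_n$ is convex and contains $u^{\otimes n}$ for every $u\in\mathcal C$.

**1) BS form.** With $\Theta_\sigma=K^*(I_R\otimes\sigma^{-1})K$, we have $\hat I=\inf_{\sigma\succ0}\operatorname{tr}\omega\log\Theta_\sigma$. If $\rho\succ0$ and $\omega_{RB}=\rho_R^{1/2}J\rho_R^{1/2}$ is the joint input–output state, then
$$\hat I=\inf_{\sigma\succ0}\hat D(\omega_{RB}\,\|\,\rho_R\otimes\sigma),\qquad\hat D(X\|\pi)=\operatorname{tr}X\log(X^{1/2}\pi^{-1}X^{1/2}).$$
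Here $\hat D$ is the BS relative entropy, with the logarithm taken on the support of $X$.

*Proof.* For $\sigma\succ0$, the conditions $KuK^*\preceq I_R\otimes\sigma$ and $u\preceq\Theta_\sigma^{-1}$ both say that $\sigma^{-1/2}Ku^{1/2}$ is a contraction. If $u\in\mathcal C$ and $0<\delta<1$, then $(1-\delta)u$ satisfies them for some $\sigma\succ0$. Operator monotonicity of the logarithm gives the first claim. For the second, take $E=\operatorname{supp}\omega_{RB}$ and $K=\rho_R^{-1/2}\omega_{RB}^{1/2}$. With this choice $\omega=\omega_{RB}$. ∎

**2) Support function.** Let $h(W)=\max_{u\in\mathcal C}\operatorname{tr}uW$. Then $\operatorname{tr}UW^{\otimes n}\le h(W)^n$ for all $U\in\mathcal C_n$ and $W\succeq0$.

*Proof.* The semidefinite program defining $h(W)$ is strictly feasible. By duality, there is $M\succeq0$ on $RB$ with $K^*MK\succeq W$ and $\operatorname{tr}_RM\preceq h(W)I_B$. If $K^{\otimes n}UK^{*\otimes n}\preceq I\otimes\sigma$, then
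$$\operatorname{tr}UW^{\otimes n}\le\operatorname{tr}\big[(I\otimes\sigma)M^{\otimes n}\big]\le h(W)^n. \qquad∎$$

**3) An additive lower bound.** If $M\succeq0$, $\operatorname{tr}_RM\preceq I_B$, and $W=K^*MK\succ0$, then
$$\hat I_n\ge n\big(H(\omega)+\operatorname{tr}\omega\log W\big).$$

*Proof.* As above, $\operatorname{tr}UW^{\otimes n}\le1$ for $U\in\mathcal C_n$. For $U\succ0$, the Gibbs variational principle and the Golden–Thompson inequality give
$$H(\omega^{\otimes n})+\operatorname{tr}\omega^{\otimes n}(\log U+\log W^{\otimes n})\le\log\operatorname{tr}UW^{\otimes n}\le0. \qquad∎$$

**Example 1.** The *binary pure-state channel* maps a uniform bit $\pm$ to $|\psi_\pm\rangle=\sqrt{1-\alpha}\,|0\rangle\pm\sqrt\alpha\,|1\rangle$, where $0<\alpha<1$. Here $K|x\rangle=|x\rangle|\psi_x\rangle$ and $\omega=I/2$. Put $c=(\sqrt{1-\alpha}+\sqrt\alpha)^2$.

The choice $\sigma\propto\operatorname{diag}(\sqrt{1-\alpha},\sqrt\alpha)$ gives $\Theta_\sigma=cI$. The choice $M=\sum_x|x\rangle\langle x|\otimes|\phi_x\rangle\langle\phi_x|$, with $|\phi_\pm\rangle=(|0\rangle\pm|1\rangle)/\sqrt2$, gives $W=cI/2$. By Properties 1 and 3,
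$$\hat I_n=n\log\big(1+2\sqrt{\alpha(1-\alpha)}\big).$$
The approximate simulation rate is the binary entropy of $\alpha$. The ratio of the two rates is unbounded as $\alpha\to0$.

## III. Exact Simulation Rate

We now let Alice and Bob simulate $n$ uses of the channel. Define the *exact simulation rate*
$$R^*=\lim_{n\to\infty}\frac1nL^*(\mathcal N^{\otimes n},\rho^{\otimes n}).$$
The sequence $\hat I_n$ is subadditive, so Theorem 1 gives the multiletter characterization $R^*=\lim_n\hat I_n/n$. This limit can be strictly smaller than $\hat I_1$ (Proposition 1 below). We show that it nonetheless has a single-letter form.

Let $\mathcal F$ be the set of bounded continuous functions from the strip $0\le\operatorname{Re}z\le1$ to the $r\times r$ matrices that are analytic in the interior. Define
$$\Gamma(\mathcal N,\rho)=\inf_{0<\theta<1}\ \inf_{\substack{f\in\mathcal F\\ f(\theta)=\omega^{1/2}}}\ \frac2\theta\log\ \sup_{t\in\mathbb R}\ \max\Big\{\|f(it)\|_2,\ \operatorname{tr}\sqrt{\operatorname{tr}_R\big[Kf(1+it)f(1+it)^*K^*\big]}\Big\}. \tag{5}$$
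Only one copy of the channel appears in (5). The function $f$ plays the part of an auxiliary random variable.

The following is our main result.

**Theorem 2 (Single-letter characterization of $R^*$).** *For every channel $\mathcal N$ and input state $\rho$,*
$$R^*=\Gamma(\mathcal N,\rho).$$
*More precisely, $n\Gamma\le\hat I_n\le n\Gamma+r^2\log(n+1)$ for all $n$, and*
$$n\Gamma\le L^*(\mathcal N^{\otimes n},\rho^{\otimes n})\le n\Gamma+O(\log n).$$
*The last bounds also hold for one-way codes if $J\succ0$, or if $\mathcal N$ is classical–quantum and $\rho$ is diagonal.*

### A. Single-Letterization by Interpolation

We prove a statement about general convex sets. Let $\mathcal C$ be any compact convex set of positive semidefinite $r\times r$ matrices that contains a positive definite matrix. Let $h(W)=\max_{u\in\mathcal C}\operatorname{tr}uW$, and define
$$\|a\|_{\mathcal C}=\inf_{u\in\mathcal C,\ u\succ0}\|u^{-1/2}a\|_2 .$$
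This is a norm, because $\mathcal C$ is bounded and $\operatorname{tr}a^*u^{-1}a$ is jointly convex in $(u,a)$. Under the pairing $\operatorname{tr}(ga)$, its dual norm is
$$\sup_{u\in\mathcal C,\ u\succ0}\|gu^{1/2}\|_2=h(g^*g)^{1/2}.$$

For a state $\omega$ and $0<\theta<1$, put
$$M_\theta=\inf_{f\in\mathcal F,\ f(\theta)=\omega^{1/2}}\ \sup_t\max\{\|f(it)\|_2,\|f(1+it)\|_{\mathcal C}\},$$
$$\Gamma_\theta=\frac2\theta\log M_\theta,\qquad\Gamma_{\mathcal C}(\omega)=\inf_\theta\Gamma_\theta .$$
Thus $M_\theta$ is the norm of $\omega^{1/2}$ in the complex interpolation space between $\|\cdot\|_2$ and $\|\cdot\|_{\mathcal C}$.

Calderón's duality theorem [25, Cor. 4.5.2] states that, in finite dimensions, the dual of an interpolation norm equals the interpolation norm of the two dual norms. In our case,
$$M_\theta=\sup\big\{|\operatorname{tr}g(\theta)\omega^{1/2}|:\ g\in\mathcal F,\ \ \|g(it)\|_2\le1,\ \ h\big(g(1+it)^*g(1+it)\big)\le1\ \ \forall t\big\}. \tag{6}$$
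(The functions in [25] vanish as $|t|\to\infty$. Multiplying by $e^{\delta(z-\theta)^2}$ and letting $\delta\downarrow0$ shows that this does not change the norms.)

**Theorem 3.** *Let $n\ge1$.*

*(a) Suppose that $U\succ0$ satisfies $\operatorname{tr}UW^{\otimes n}\le h(W)^n$ for all $W\succeq0$. Then, for all $\omega$ and $\theta$,*
$$\frac1\theta\log\operatorname{tr}\big(\omega^{\otimes n}U^{-\theta}\big)\ge n\Gamma_\theta,\qquad\text{and}\qquad-\operatorname{tr}\omega^{\otimes n}\log U\ge n\Gamma_{\mathcal C}(\omega).$$

*(b) There is $U_n\succ0$ in the convex hull of $\{u^{\otimes n}:u\in\mathcal C\}$ such that, for all $\omega$ and $\theta$,*
$$\frac1\theta\log\operatorname{tr}\big(\omega^{\otimes n}U_n^{-\theta}\big)\le n\Gamma_\theta+r^2\log(n+1),$$
*and*
$$-\operatorname{tr}\omega^{\otimes n}\log U_n\le n\Gamma_{\mathcal C}(\omega)+r^2\log(n+1).$$

*Proof.* For $U\succ0$, the quantity $\theta^{-1}\log\operatorname{tr}(\omega^{\otimes n}U^{-\theta})$ is at least $-\operatorname{tr}\omega^{\otimes n}\log U$ by Jensen's inequality, and it converges to that value as $\theta\downarrow0$. So in each part the second inequality follows from the first.

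(a) Let $b=U^{-\theta/2}(\omega^{1/2})^{\otimes n}$, so that $\|b\|_2^2=\operatorname{tr}(\omega^{\otimes n}U^{-\theta})$. For $g$ as in (6), consider the bounded analytic function
$$\varphi(z)=\operatorname{tr}\big[g(z)^{\otimes n}U^{z/2}b\big].$$
Since $U^{it/2}$ is unitary,
$$|\varphi(it)|\le\|g(it)\|_2^n\,\|b\|_2\le\|b\|_2 .$$
With $W=g(1+it)^*g(1+it)$, the hypothesis on $U$ gives
$$|\varphi(1+it)|\le\big(\operatorname{tr}UW^{\otimes n}\big)^{1/2}\|b\|_2\le\|b\|_2 .$$
By the three-lines theorem, $|\operatorname{tr}g(\theta)\omega^{1/2}|^n=|\varphi(\theta)|\le\|b\|_2$. Taking the supremum over $g$ gives $M_\theta^n\le\|b\|_2$.

(b) The entries of $u^{\otimes n}$ are monomials of degree $n$ in the entries of $u$. Hence the real span of $\{u^{\otimes n}:u\in\mathcal C\}$ has dimension $\kappa\le(n+1)^{r^2}$.

Choose $u_1,\dots,u_\kappa\in\mathcal C$ so that $u_1^{\otimes n},\dots,u_\kappa^{\otimes n}$ form a basis of this span with the largest absolute determinant. By Cramer's rule, every $u^{\otimes n}$ has coordinates in $[-1,1]$ in this basis. Therefore $U_n=\kappa^{-1}\sum_iu_i^{\otimes n}$ satisfies
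$$u^{\otimes n}\preceq\kappa U_n\qquad\text{for all }u\in\mathcal C .$$
In particular $U_n\succ0$, and for every matrix $a$,
$$\|(\kappa U_n)^{-1/2}a^{\otimes n}\|_2\le\inf_{u\in\mathcal C,\ u\succ0}\|u^{-1/2}a\|_2^n=\|a\|_{\mathcal C}^n. \tag{7}$$

Let $f\in\mathcal F$ have $f(\theta)=\omega^{1/2}$, and suppose that $\|f(it)\|_2\le\xi$ and $\|f(1+it)\|_{\mathcal C}\le\xi$ for all $t$. By (7), the function $(\kappa U_n)^{-z/2}f(z)^{\otimes n}$ has Hilbert–Schmidt norm at most $\xi^n$ on both boundary lines. The three-lines theorem at $z=\theta$ gives
$$\kappa^{-\theta}\operatorname{tr}\big(\omega^{\otimes n}U_n^{-\theta}\big)\le\xi^{2n}.$$
Taking the infimum over $f$ completes the proof. ∎

*Proof of Theorem 2.* Take $\mathcal C$ as in (2). For a matrix $a$, put $Q=\operatorname{tr}_R(Kaa^*K^*)$. The proof of Property 1 gives
$$\|a\|_{\mathcal C}^2=\inf_{\sigma\succ0}\operatorname{tr}a^*\Theta_\sigma a=\inf_{\sigma\succ0}\operatorname{tr}\sigma^{-1}Q=\big(\operatorname{tr}\sqrt Q\big)^2 .$$
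The last step follows from the Cauchy–Schwarz inequality, with equality approached as $\sigma\to\sqrt Q/\operatorname{tr}\sqrt Q$. Hence $\Gamma_{\mathcal C}(\omega)=\Gamma(\mathcal N,\rho)$.

*Converse:* By Property 2, Theorem 3(a) applies to every positive definite $U\in\mathcal C_n$. Thus $\hat I_n\ge n\Gamma$.

*Achievability:* The operator $U_n$ of Theorem 3(b) lies in $\mathcal C_n$. Thus $\hat I_n\le n\Gamma+r^2\log(n+1)$.

Now apply Theorem 1 to $\mathcal N^{\otimes n}$. Apart from the trivial case $d_Ad_B=1$, we have $s=\Theta(n)$. If $J\succeq\mu I$, then $J^{\otimes n}\succeq\mu^nI$, so the additional term for one-way codes is $O(1)$. ∎

### B. Approximate Simulation Rate

Suppose that the output on a purification of $\rho^{\otimes n}$ need only be correct up to a vanishing trace distance. The optimal rate is then $I(R;B)=D(\omega_{RB}\|\rho_R\otimes\omega_B)$, where $D$ is the Umegaki relative entropy [9]. The next theorem says when exactness comes for free.

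**Theorem 4.** *Let $\rho\succ0$. Then $\Gamma(\mathcal N,\rho)\ge I(R;B)$, with equality if and only if $\omega_{RB}$ commutes with $\rho_R\otimes\omega_B$.*

*Proof.* We use the fact that, for $X\succeq0$ and $\pi\succ0$, we have $\hat D(X\|\pi)\ge D(X\|\pi)$, with equality if and only if $X$ and $\pi$ commute [26, Thm. 4.3].

Restrict $B$ to the support of $\omega_B$, which leaves (5) unchanged, and put $\pi=\rho_R\otimes\omega_B$. Take $K=\rho_R^{-1/2}\omega_{RB}^{1/2}$, so that $\omega=\omega_{RB}$. The operator $M=\omega_B^{-1/2}\omega_{RB}\,\omega_B^{-1/2}$ satisfies $\operatorname{tr}_RM=I_B$ and
$$K^*MK=\big(\omega^{1/2}\pi^{-1/2}\omega^{1/2}\big)^2 .$$
By Property 3 and Theorem 2,
$$\Gamma\ge H(\omega)+2\hat D(\omega\|\pi^{1/2})\ge H(\omega)+2D(\omega\|\pi^{1/2})=D(\omega\|\pi)=I(R;B).$$
The second inequality is strict unless $\omega$ and $\pi$ commute. If they do commute, then
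$$\Gamma\le\hat I_1\le\hat D(\omega\|\pi)=I(R;B). \qquad∎$$

For a classical channel with a diagonal input, the commutation is automatic, and we recover the rate $I(X;Y)$ of [7]. For a classical–quantum channel, the exact rate equals the Holevo information precisely when every $\rho_x$ commutes with the average output.

## IV. Exact Simulation Capacity

We now drop the assumption of an i.i.d. input. Let $C_n$ be the infimum, over exact codes for $\mathcal N^{\otimes n}$, of the largest expected length over all input states on $A^{\otimes n}$.

**Theorem 5.** *We have $\lim_nC_n/n=\sup_\rho\Gamma(\mathcal N,\rho)$. The same holds for one-way codes if $J\succ0$ or $\mathcal N$ is classical–quantum.*

*Proof.* Denote the supremum by $\Gamma^*$. The converse follows from Theorem 2 by using i.i.d. inputs.

For achievability, use the code built from $U_n$, which does not depend on the input. By (4), its expected length on an input $\rho_n$ is at most $-\operatorname{tr}\omega_n\log U_n+O(\log n)$, where $\omega_n=K^{*\otimes n}\rho_n^{\mathsf T}K^{\otimes n}$. Since $U_n$ is permutation invariant, we may assume that $\rho_n$ is as well.

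Every permutation-invariant state satisfies $\rho_n\preceq(n+1)^{d_A^2}\int\rho^{\otimes n}\,d\rho$ for a fixed probability measure $d\rho$ [27]. By Jensen's inequality and Theorem 3(b),
$$-\operatorname{tr}\omega_n\log U_n\le\frac1\theta\log\operatorname{tr}\big(\omega_nU_n^{-\theta}\big)\le n\sup_\rho\Gamma_\theta+\Big(r^2+\frac{d_A^2}\theta\Big)\log(n+1).$$

It remains to show that $\limsup_{\theta\downarrow0}\sup_\rho\Gamma_\theta\le\Gamma^*$. Fix $k$. By Theorem 3(a),
$$k\Gamma_\theta\le\frac1\theta\log\operatorname{tr}\big(\omega^{\otimes k}U_k^{-\theta}\big).$$
As $\theta\downarrow0$, the right-hand side converges uniformly in $\rho$ to $-\operatorname{tr}\omega^{\otimes k}\log U_k$, which is at most $k\Gamma^*+r^2\log(k+1)$. Dividing by $k$ and letting $k\to\infty$ proves the claim.

The one-way codes of Appendix B satisfy the same bounds. In the classical–quantum case they are applied to the dephased input. ∎

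## V. Computing $\Gamma$

Every admissible pair $(\theta,f)$ in (5) gives an upper bound on $\Gamma$, and every $M$ in Property 3 gives a lower bound. Moreover, $\hat I_n$ is a convex program, and $\hat I_n/n$ is within $r^2\log(n+1)/n$ of $\Gamma$. Hence $\Gamma$ can be computed to any prescribed accuracy.

In Example 1 and in the commuting case of Theorem 4, we have $\Gamma=\hat I_1$. This fails in general, just as the common entropy of [1] fails to be additive.

**Proposition 1.** *Consider the classical–quantum channel with a uniform binary input and outputs*
$$\rho_\pm=\frac14\begin{bmatrix}3&\pm1\\ \pm1&1\end{bmatrix}.$$
*Then $\hat I_2<2\hat I_1$, and hence $\Gamma<\hat I_1$.*

The proof is in Appendix C.

**Remark** (Relationship to entanglement theory): Theorem 3 is not specific to channel simulation. For a bipartite state $\omega$, the Rains bound [28] on distillable entanglement is the minimum of $D(\omega\|u)$ over
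$$\mathcal P=\{u\succeq0:\ \|u^{\mathsf T_B}\|_1\le1\},$$
where $\mathsf T_B$ is the partial transpose. This bound is not additive [29]. Let $\mathcal P_n$ be the corresponding set for $n$ copies.

**Corollary 1.** *The regularized Rains bound has the single-letter form*
$$\lim_{n\to\infty}\frac1n\min_{U\in\mathcal P_n}D(\omega^{\otimes n}\|U)=\Gamma_{\mathcal P}(\omega)-H(\omega).$$

*Proof.* The set $\mathcal P_n$ is convex and contains $u^{\otimes n}$ for every $u\in\mathcal P$, so Theorem 3(b) gives the upper bound.

By semidefinite duality, $h(W)=\min\{\|X^{\mathsf T_B}\|_\infty:X\succeq W\}$. For $W\succeq0$, a minimizer $X$, and $U\in\mathcal P_n$,
$$\operatorname{tr}UW^{\otimes n}\le\operatorname{tr}UX^{\otimes n}\le\|X^{\mathsf T_B}\|_\infty^n=h(W)^n .$$
Theorem 3(a) then gives the lower bound. Restricting to $U\succ0$ loses nothing, since a small multiple of the maximally mixed state can be mixed in. ∎

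## VI. Conclusion

We showed that the cost of simulating a quantum channel exactly, with unlimited entanglement, is governed by the Belavkin–Staszewski relative entropy, and we gave a single-letter characterization of the resulting rate. In contrast to the classical case, exactness increases the rate unless a commutation condition holds.

Three questions remain. Can the backward link be removed for every channel? Does a finite-dimensional family of functions $f$ suffice in (5), in analogy with a cardinality bound? What is the exact rate when the shared resource is limited, and in particular what is the exact common information of a separable quantum state?

## Appendix A: Proof of Lemma 1

Put $\tilde Z_k=\sigma^{-1/2}Z_k\sigma^{-1/2}$, acting on $RB_k$, and $\bar Z_k=\operatorname{tr}_BZ_k$, acting on $R$. Both lie between $0$ and $I/\lambda$. Hence $Y_k=\tilde Z_k-\bar Z_k$ has norm at most $1/\lambda$. Since $\sum_k\bar Z_k=I$, the stated identity holds with $Y=\sum_kY_k$.

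Purify each copy of $\sigma$ separately, and let $\Omega$ be the product of these purifications. Let $P_k$ project the $k$th purified port onto its purification, and let $Q_k=I-P_k$. Then
$$P_k\tilde Z_kP_k=\bar Z_kP_k,\qquad P_kY_kP_k=0,\qquad P_kY_k^2P_k\preceq P_k\tilde Z_k^2P_k\preceq\lambda^{-1}\bar Z_k .$$
Consequently $Y=C+C^*+C_0$, where
$$C=\sum_kQ_kY_kP_k,\qquad C_0=\sum_kQ_kY_kQ_k .$$

For $S\subseteq[1:N]$, let $\xi_S$ be the projection of a vector $\xi$ onto the range of $\prod_{k\in S}Q_k\prod_{k\notin S}P_k$. Say that $\xi$ has *weight at most $q$* if $\xi_S=0$ whenever $|S|>q$.

Let $\xi$ have weight at most $p-1$. Then $(C\xi)_S=\sum_{k\in S}Q_kY_kP_k\,\xi_{S\setminus\{k\}}$, and this vanishes unless $|S|\le p$. By the Cauchy–Schwarz inequality,
$$\|C\xi\|^2\le p\sum_k\|Y_kP_k\xi\|^2\le\frac p\lambda\sum_k\langle\xi,\bar Z_k\xi\rangle=\frac p\lambda\|\xi\|^2 .$$
The operator $C^*$ lowers the weight by one, so the same bound holds for $C^*\xi$ by taking adjoints. The operator $C_0$ preserves each subspace indexed by $S$ and has norm at most $|S|/\lambda$ there. Since $p\le\lambda$, we conclude that $Y\xi$ has weight at most $p$ and
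$$\|Y\xi\|\le3\sqrt{p/\lambda}\,\|\xi\| .$$

Each vector $|i\rangle_R\otimes\Omega$ has weight zero. Applying the last bound $p$ times gives
$$\operatorname{tr}(\Sigma Y^{2p})=\sum_{i=1}^{d_A}\big\|Y^p(|i\rangle\otimes\Omega)\big\|^2\le d_A(9p/\lambda)^p. \qquad∎$$

## Appendix B: One-Way Codes for Theorem 1

The backward link is used only in step 4 of the code.

*Classical–quantum channels.* Alice first reads $x$ and runs the code on $|x\rangle\langle x|$. On outcome $\perp$, she prepares $\rho_x$ and teleports it. The output is exactly $\rho_x$. The expected length is that of the original code on the dephased input.

*Channels with $J\succeq\mu I$.* We replace step 4 by an approximate one-way transfer, using the convex split method [17], and then repair the error.

Let the input be half of a normalized maximally entangled state $\Phi$ on $RA$. Let $\psi$ be the pure state on $RA'F$ after outcome $\perp$, where $A'$ consists of Alice's input and her share of the purification of $\beta$. We restrict $A'$ to the support of $\psi_{A'}$. Note that $\psi_R=I/d_A$.

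Let Alice and Bob also share $N'-1$ copies of a purification of $\psi_{A'}$. Alice prepares a register in a uniform superposition of $k\in[1:N']$. Controlled on this register, she moves $A'$ to position $k$ among her $N'$ systems. She then teleports the register to Bob using $\lceil2\log N'\rceil$ bits.

The state of $R$ and her $N'$ systems is now $d_A^{-1}\sum_k\tau_k$, in the notation of Lemma 1 with $\sigma=\psi_{A'}$ and $Z_k=d_A\psi_{RA'}/N'$. By (1), we may take $\lambda=N'/d_A^2$. The lemma with $p=1$ shows that this state differs from $\psi_R\otimes\Sigma$ in trace norm by
$$\frac1{d_A}\big\|\Sigma^{1/2}Y\Sigma^{1/2}\big\|_1\le\frac1{d_A}\big\|I_R\otimes\Sigma^{1/2}\big\|_2\,\big\|Y\Sigma^{1/2}\big\|_2\le\frac{3d_A}{\sqrt{N'}}=:\eta .$$

Bob holds a purification of this state. By Uhlmann's theorem, he has an operation whose output, together with $R$, is within $2\sqrt\eta$ of $\Phi$ in trace norm. He applies this operation and then $\mathcal N$. The resulting channel in the branch $\perp$ has a Choi operator $J_\perp$ with $\|J_\perp-J\|_1\le2d_A\sqrt\eta$.

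Choose $N'=\lceil144\,d_A^6/\mu^4\rceil$. Then $\|J_\perp-J\|_1\le\mu$, so $J_\perp\preceq2J$. The modified code therefore simulates a channel with Choi operator
$$J'=\frac s{s+1}J+\frac1{s+1}J_\perp\preceq\frac{s+2}{s+1}J .$$
It follows that $J''=(s+2)J-(s+1)J'$ is the Choi operator of a channel.

The final code begins with a biased coin flip by Alice, which she announces. With probability $(s+1)/(s+2)$, the parties run the modified code. Otherwise Alice applies the channel $J''$ and teleports its output. This code is exact and one-way. Its expected length exceeds the bound (4) by at most
$$1+\frac{2s}{s+2}+\frac{\lceil2\log N'\rceil}{s+1}=O\Big(1+\frac1s\log\frac1\mu\Big). \qquad∎$$

## Appendix C: Proof of Proposition 1

By Property 1, $\hat I_1=\inf_\sigma\frac12\sum_\pm\hat D(\rho_\pm\|\sigma)$. The objective is convex in $\sigma$ and invariant under conjugation by $\operatorname{diag}(1,-1)$. It diverges as $\sigma$ becomes singular. Hence the infimum is attained at a diagonal $\sigma\succ0$.

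Write $\rho=\rho_+$. By the same symmetry, $\hat I_1=\hat D(\rho\|\sigma)$, and $\hat I_2\le\hat D(\rho^{\otimes2}\|\sigma')$ for every diagonal state $\sigma'\succ0$.

Let $G\ne0$ be a real diagonal matrix with $\operatorname{tr}\sigma G=0$. For small $\epsilon$, $\sigma_\epsilon=\sigma^{\otimes2}(I+\epsilon\,G\otimes G)$ is a diagonal state. It suffices to show that $\hat D(\rho^{\otimes2}\|\sigma_\epsilon)$ has a nonzero derivative at $\epsilon=0$.

Put $\Lambda=\sigma^{-1/2}\rho\,\sigma^{-1/2}$ and $X=\Lambda^{1/2}\sigma\Lambda^{1/2}$. The polar decomposition $\sigma^{-1/2}\rho^{1/2}=\Lambda^{1/2}V$ gives $V\rho V^*=X$. Therefore
$$\hat D(\rho^{\otimes2}\|\sigma_\epsilon)=\operatorname{tr}X^{\otimes2}\log\Big[(\Lambda^{1/2})^{\otimes2}(I+\epsilon\,G\otimes G)^{-1}(\Lambda^{1/2})^{\otimes2}\Big].$$

Let $P\succ0$ have eigenvalues $p_a$, and let $Q$ be Hermitian. In the eigenbasis of $P$, the derivative of $\ln$ at $P$ in the direction $P^{1/2}QP^{1/2}$ has entries $Q_{ab}\,(\nu/2)/\sinh(\nu/2)$, where $\nu=\ln(p_a/p_b)$. The factor $(\nu/2)/\sinh(\nu/2)$ is the characteristic function of the density $w(t)=\frac\pi2\operatorname{sech}^2(\pi t)$. So this derivative equals $\int w(t)P^{it}QP^{-it}dt$.

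Taking $P=\Lambda^{\otimes2}$ and $Q=-G\otimes G$, we obtain
$$\frac d{d\epsilon}\hat D(\rho^{\otimes2}\|\sigma_\epsilon)\Big|_{\epsilon=0}=-\log e\int w(t)\,\gamma(t)^2\,dt,\qquad\gamma(t)=\operatorname{tr}\big(X\Lambda^{it}G\Lambda^{-it}\big).$$
The function $\gamma$ is real. We show that it is not identically zero.

If $\sigma=I/2$, then $\gamma(t)=\operatorname{tr}\rho G\ne0$.

Otherwise, both $\sigma$ and $G$ are diagonal and not multiples of $I$. The matrix $\Lambda$ is real, symmetric, and not diagonal, so it has distinct eigenvalues $\lambda_1,\lambda_2$. In a real eigenbasis of $\Lambda$, the off-diagonal entries $\sigma_{12}$ and $G_{12}$ are nonzero. Hence
$$\gamma(t)=\text{const}+2\sqrt{\lambda_1\lambda_2}\,\sigma_{12}G_{12}\cos\big(t\ln(\lambda_1/\lambda_2)\big),$$
which is not constant.

In both cases the derivative is strictly negative. Thus $2\Gamma\le\hat I_2<2\hat I_1$. ∎
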